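\documentclass[11pt, twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{thm-restate,hyperref}
\usepackage[top=1.5in, bottom=1.5in, left=1.25in, right=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\op}[1]{\operatorname{{#1}}}
\newcommand{\mc}[1]{\mathcal{{#1}}}

\begin{document}
\title{Prescribing the Group Ring Cohomology of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

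\begin{abstract}
Hopf showed that $H^1(G;kG)$ has dimension $0$, $1$ or $\infty$, and Farrell extended this trichotomy to degree two and to the first nonvanishing degree.
We show that it fails in every degree $n\ge3$.
In fact, every finitely presented module over every finitely presented group occurs as $H^n(G;\Z G)$ for a torsion free hyperbolic group $G$, and finitely many pairwise nonconsecutive degrees can be prescribed at once.
The groups are Dehn fillings, and their cohomology is computed with Wang's spectral sequence.
As a consequence, we determine how the cohomological dimension of a $3$-dimensional hyperbolic group can depend on the coefficient field.
For instance, it can be $3$ over $\Q$ and $2$ over every finite field.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a finitely generated group and let $k$ be a field.
Hopf's theorem on ends \cite{Hopf} says that $H^1(G;kG)$ has dimension $0$, $1$ or $\infty$.
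In \cite{Far74}, Farrell proved the same for $H^2(G;\F_2G)$ when $G$ is finitely presented and has an element of infinite order.
In \cite{Far75}, he showed that if $G$ has a finite classifying space, then the first nonzero group among the $H^n(G;kG)$ has dimension $1$ or $\infty$.
Dimension one is the manifold-like case, and these theorems are the starting point for Bowditch's characterization of virtual surface groups \cite{Bow04}.
They leave the following question, which to our knowledge has remained open.

\begin{question}\label{q: trichotomy}
Suppose $G$ has a finite classifying space.
Does $H^n(G;kG)$ have dimension $0$, $1$ or $\infty$ for every $n$?
More generally, which modules occur as $H^n(G;\Z G)$?
\end{question}

The following example suggests where to look.
Take three copies of a compact oriented hyperbolic $3$-manifold $X$ with connected totally geodesic boundary, glue them along the boundary, and let $A$ be the fundamental group of the result.
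The group $H^3(A;\Z A)$ has a generator for each lift of a copy of $X$ and a three term relation for each lift of $\partial X$.
Its rank is infinite.
However, if $K\trianglelefteq A$ and each of the three copies of $\pi_1X$ surjects onto $A/K$, then
\begin{equation}\label{eq: theta example}
H_0\left(K;H^3(A;\Z A)\right)\cong\Z^3/\langle(1,1,1)\rangle\cong\Z^2.
\end{equation}
In \cite{Wang}, Wang uses the Cohen-Lyndon property to compute the group ring cohomology of a long Dehn filling from the homology of its kernel.
In the top degree the answer is a module of coinvariants, just as in (\ref{eq: theta example}).
We use this computation to build groups with prescribed cohomology.

\begin{restatable}{theorem}{MainThm}\label{thm: main}
Let $Q$ be a finitely presented group and let $I$ be a nonempty finite set of integers $n\ge3$, no two of which are consecutive.
For each $n\in I$, let $M_n$ be a finitely presented right $\Z Q$-module.
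Then there is a torsion free hyperbolic group $G$ and a surjection $G\surj Q$ with finitely generated kernel such that
\[
H^n(G;\Z G)\cong M_n
\]
as right $\Z G$-modules for all $n\in I$.
Moreover, $G$ has a finite classifying space of dimension $\max I$, and $H^i(G;\Z G)=0$ whenever $i\ge3$ and neither $i$ nor $i+1$ is in $I$.
\end{restatable}

If $G$ is torsion free and hyperbolic and $n=\op{cd}G$, then $H^n(G;\Z G)$ is a nonzero finitely presented module over the finitely presented group $G$.
So Theorem \ref{thm: main} determines exactly which modules occur in the top degree when $n\ge3$.
Taking $Q$ to be trivial answers the first half of Question \ref{q: trichotomy}.

\begin{cor}\label{cor: abelian}
For every $n\ge3$ and every nonzero finitely generated abelian group $M$, there is a torsion free hyperbolic group $G$ with $\op{cd}G=n$ and $H^n(G;\Z G)\cong M$.
In particular, for every $r\ge1$ there is such a group with $\dim_kH^n(G;kG)=r$ for all fields $k$.
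\end{cor}

The nonzero finitely generated examples previously known to us are cyclic.
Orientable aspherical manifolds and pseudomanifolds give $\Z$, and finite cyclic groups arise from the Coxeter groups of Bestvina and Mess \cite{BM91} and Dranishnikov \cite{Dra97}.

We describe two further applications.

\subsection{The Gromov Boundary}
By \cite[Corollaries 1.3 and 1.4]{BM91}, a torsion free hyperbolic group satisfies $\dim\partial G=\op{cd}G-1$, and $H^n(G;\Z G)$ is equivariantly isomorphic to the reduced \v{C}ech cohomology $\check{H}^{n-1}(\partial G;\Z)$.
Theorem \ref{thm: main} therefore prescribes the cohomology of the boundary together with the action on it.
Here is a sample statement.

\begin{cor}\label{cor: boundary}
Let $m\ge2$, let $r\ge1$ and let $\Lambda\le\op{GL}_r(\Z)$ be finitely generated.
There is a torsion free hyperbolic group $G$ such that $\dim\partial G=m$, $\check{H}^m(\partial G;\Z)\cong\Z^r$, and the action of $G$ on this group has image $\Lambda$.
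\end{cor}
\begin{proof}
Let $Q$ be a finitely generated free group surjecting onto $\Lambda$.
The module $\Z^r$ is finitely presented over $\Z Q$, with relations recording how the generators of $Q$ and their inverses act on a basis.
Apply Theorem \ref{thm: main} with $I=\{m+1\}$.
\end{proof}

\subsection{Dimension over Fields}
Write $\F_0=\Q$, and call $p$ a \emph{characteristic} if it is zero or a prime.
For a group $G$ of finite cohomological dimension, let $\Pi(G)$ be the set of characteristics $p$ for which $\op{cd}_{\F_p}G<\op{cd}G$.

The standard groups with $\Pi(G)\neq\emptyset$ are torsion free finite index subgroups of Coxeter groups \cite{BM91, Dra97, DL}.
For these, Davis's formula \cite{Davis} expresses $H^*(G;\Z G)$ as a direct sum of copies of finitely many finitely generated groups.
Hence they satisfy $\op{cd}_{\F_p}G\ge\op{cd}_\Q G$, with equality for all but finitely many $p$.
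Dranishnikov \cite{Dra07} showed that the analogous inequality fails for Markov compacta, a class of spaces modeled on boundaries of hyperbolic groups.
We show that both conclusions fail for hyperbolic groups themselves.

\begin{restatable}{theorem}{FieldThm}\label{thm: fields}
Let $n\ge3$ and let $\Pi$ be a set of characteristics.
There is a torsion free hyperbolic group $G$ with $\op{cd}G=n$ and $\Pi(G)=\Pi$ if and only if one of the following holds.
\begin{enumerate}
\item $0\in\Pi$, and the set of primes outside $\Pi$ is finite and nonempty.
\item $0\notin\Pi$, and $\Pi$ is recursively enumerable.
\end{enumerate}
\end{restatable}

A torsion free group of dimension at most one over a field is free \cite{Dun}.
So when $n=3$, the set $\Pi(G)$ determines the dimension of $G$ over every field, and Theorem \ref{thm: fields} lists all of the possibilities.
The set of all primes gives the following.

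\begin{cor}\label{cor: all primes}
There is a torsion free hyperbolic group $G$ with $\op{cd}_\Q G=3$ and $\op{cd}_{\F_p}G=2$ for every prime $p$.
\end{cor}

\subsection{Related Constructions}
Theorem \ref{thm: main} is a form of the Rips construction \cite{Rips}.
Quotients of hyperbolic groups onto which a given subgroup surjects are due to Ol'shanskii \cite{Ols}, and Belegradek and Osin \cite{BO} used them to choose the kernel in the Rips construction.
Petrosyan and Sun \cite{PS} and Fournier-Facio and Sun \cite{FFS} showed that quotients of this kind can be taken without changing cohomology above degree two, for coefficients defined over the quotient.
Proposition \ref{prop: absorb} is a version of these results in which all relations are imposed in one filling, so that the kernel is free.
The spaces in Section \ref{sec: branched} are modeled on Lafont's hyperbolic P-manifolds \cite{Laf}.
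The new step is to apply such a filling to the stabilizers of generators of $H^n(A;\Z A)$.

Our method says nothing about which modules occur in degree two.
We also do not know whether the assumption on consecutive degrees in Theorem \ref{thm: main} is necessary.

\subsection{Outline}
Section \ref{sec: prelim} collects facts about cohomology, malnormal subgroups and hyperbolic manifolds.
Section \ref{sec: filling} contains the form of Wang's spectral sequence that we need and the construction of the filling.
In Section \ref{sec: branched} we build the groups to be filled.
Theorems \ref{thm: main} and \ref{thm: fields} are proved in Section \ref{sec: main}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Group Ring Coefficients}
A reference for this subsection is \cite[Chapter VIII]{Brown}.
Suppose $A$ has a finite classifying space $Z$.
The complex $\op{Hom}_A(C_*(\tilde{Z}),\Z A)$ consists of finitely generated free right $\Z A$-modules.
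It is the complex of compactly supported cellular cochains on $\tilde{Z}$, so
\[
H^*(A;\Z A)\cong H^*_c(\tilde{Z};\Z).
\]
We let deck transformations act on the right, which makes this an isomorphism of right modules.
If $\op{cd}A\le n$, then $H^n(A;\Z A)$ is finitely presented and
\begin{equation}\label{eq: top degree}
H^n(A;V)\cong H^n(A;\Z A)\otimes_{\Z A}V
\end{equation}
for every left $\Z A$-module $V$.
If $A=A_1*\cdots*A_m$ and each factor has a finite classifying space, then
\begin{equation}\label{eq: free product}
H^i(A;\Z A)\cong\bigoplus_{j=1}^mH^i(A_j;\Z A_j)\otimes_{\Z A_j}\Z A\qquad\text{for }i\ge2.
\end{equation}

\begin{notation}
For a right $\Z A$-module $D$ and $K\trianglelefteq A$, we write $D_K=H_0(K;D)=D\otimes_{\Z A}\Z[A/K]$.
\end{notation}

\subsection{Malnormal Families}
In this subsection $A$ is a torsion free hyperbolic group.

\begin{definition}
A family of subgroups $P_1,\dots,P_m$ of $A$ is \emph{malnormal} if $P_i\cap gP_jg^{-1}\neq1$ implies that $i=j$ and $g\in P_i$.
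\end{definition}

The factors in a free product decomposition of a malnormal subgroup form a malnormal family.

\begin{lemma}\label{lem: one subgroup}
Every noncyclic subgroup of $A$ contains, for each $r\ge2$, a free subgroup of rank $r$ which is malnormal and quasiconvex in $A$.
\end{lemma}
\begin{proof}
For $r=2$ this is a theorem of I.~Kapovich \cite[Theorem C]{Kap}.
A free group of rank two has a malnormal subgroup of rank $r$ (see, for instance, \cite[Theorem 6.14 and Proposition 4.33]{DGO}), and its finitely generated subgroups are quasiconvex.
Both properties are transitive.
\end{proof}

\begin{lemma}\label{lem: family}
Let $S_1,\dots,S_m$ be noncyclic subgroups of $A$, with repetitions allowed.
Then there are quasiconvex free subgroups $F_j\le S_j$ of rank two which form a malnormal family in $A$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem: one subgroup}, choose each $F_j\le S_j$ malnormal, quasiconvex and free of rank two.
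Call two subgroups \emph{independent} if each meets all conjugates of the other trivially.
Independence passes to subgroups.
So it suffices to take two of the chosen groups, $F$ and $F'$, and shrink them to independent subgroups of the same kind.

Suppose first that some $F\cap gF'g^{-1}$ is noncyclic.
It contains a malnormal quasiconvex subgroup $E*E'$ of $A$, with $E$ and $E'$ free of rank two.
Replace $F$ by $E$ and $F'$ by $g^{-1}E'g$.

Now suppose that all of these intersections are cyclic.
If $F\cap gF'g^{-1}\neq1$, then the cosets $F$ and $gF'$ stay uniformly close to a common geodesic line, so $FgF'$ contains an element of uniformly bounded length (compare \cite{GMRS}).
Hence there are cyclic subgroups $C_1,\dots,C_l$ such that every nontrivial intersection is conjugate to one of them.
Choose a malnormal quasiconvex subgroup $E_0*\cdots*E_l$ of $A$ inside $F$, with each $E_i$ free of rank two.
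Any two nontrivial subgroups of an infinite cyclic group intersect nontrivially, so each $C_h$ fails to be independent of at most one $E_i$.
Thus some $E_i$ is independent of all of the $C_h$, and therefore of $F'$.
Replace $F$ by this $E_i$.
\end{proof}

\subsection{Hyperbolic Manifolds}
The next lemma is a standard consequence of work of Millson and Lubotzky.

\begin{lemma}\label{lem: chambers}
For each $n\ge3$ there is a closed connected oriented hyperbolic $(n-1)$-manifold $\Sigma$ with the following property.
For every $l\ge1$, there is a compact connected oriented hyperbolic $n$-manifold with totally geodesic boundary whose oriented boundary is isometric to $l$ copies of $\Sigma$ and $l$ copies of $-\Sigma$.
\end{lemma}
\begin{proof}
By \cite{Mil}, there is a closed connected oriented hyperbolic $n$-manifold $X_0$ containing a connected, two-sided, nonseparating, totally geodesic hypersurface $\Sigma_0$.
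The subgroup $\pi_1\Sigma_0$ has infinite index in $\pi_1(X_0\setminus\Sigma_0)$.
It is the stabilizer of a hyperplane, so it is separable in $\pi_1X_0$ \cite{Ber}.
As in \cite{Lub}, take a finite quotient of $\pi_1X_0$ in which the image of $\pi_1\Sigma_0$ has index at least three in the image of $\pi_1(X_0\setminus\Sigma_0)$, and let $X$ be the corresponding regular cover.

The graph dual to the preimage of $\Sigma_0$ has at least three times as many edges as vertices.
Two edges outside a spanning tree give disjoint hypersurfaces $\Sigma,\Sigma'\subseteq X$ whose union has connected complement.
Take the $l$-fold cyclic cover of $X$ dual to $\Sigma'$ and cut it along the $l$ lifts of $\Sigma$.
The result is connected because $\Sigma'$ does not separate $X\setminus\Sigma$.
\end{proof}

\section{Dehn Filling}\label{sec: filling}

\begin{definition}
Let $P_1,\dots,P_m$ be subgroups of $\Gamma$ and let $N_i\trianglelefteq P_i$.
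The corresponding \emph{Dehn filling} is $G=\Gamma/K$, where $K$ is the normal closure of the $N_i$.
A statement holds for \emph{sufficiently long} fillings if it holds whenever all of the $N_i$ avoid some fixed finite subset of $\Gamma\setminus\{1\}$.
\end{definition}

A hyperbolic group is hyperbolic relative to any finite malnormal family of quasiconvex subgroups \cite[Theorem 7.11]{Bow12}.
So the following theorem combines the Dehn filling theorem of Osin \cite{Osin} and of Groves and Manning \cite{GM} with the Cohen-Lyndon theorem of \cite{GMS} and \cite{Sun}.
See also \cite[Section 3]{Wang}.

\begin{theorem}\label{thm: filling}
Let $P_1,\dots,P_m$ be a malnormal family of quasiconvex subgroups of a torsion free hyperbolic group $\Gamma$.
Sufficiently long Dehn fillings $G=\Gamma/K$ have the following properties.
\begin{enumerate}
\item Each $\bar{P}_i=P_i/N_i$ embeds in $G$. If every $\bar{P}_i$ is hyperbolic, then so is $G$.
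\item There are left transversals $T_i$ of $P_iK$ in $\Gamma$ such that $K$ is the free product of the subgroups $tN_it^{-1}$, for $1\le i\le m$ and $t\in T_i$.
\end{enumerate}
\end{theorem}

We only fill free groups to free groups.
In this case Wang's spectral sequence \cite[Theorem 1.1]{Wang} has two columns.
We need it for absolute cohomology and with the module structure, so we give the short proof, which follows \cite[Section 4]{Wang}.

\begin{prop}\label{prop: free filling}
In the situation of Theorem \ref{thm: filling}, suppose that (1) and (2) hold and that every $P_i$ and every $\bar{P}_i$ is free.
Let $Z$ be a finite classifying space for $\Gamma$.
Then a classifying space for $G$ is obtained by attaching finitely many cells of dimension at most two to $Z$.
In particular, $G$ is torsion free and hyperbolic.
For each $i\ge3$ there is an exact sequence
\begin{equation}\label{eq: two columns}
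0\rightarrow H^i(\Gamma;\Z\Gamma)_K\rightarrow H^i(G;\Z G)\rightarrow H_1\left(K;H^{i+1}(\Gamma;\Z\Gamma)\right)\rightarrow0
\end{equation}
in which the injection is a map of right $\Z G$-modules.
\end{prop}
\begin{proof}
Choose finite graphs $BP_j$ and $B\bar{P}_j$ as classifying spaces.
Form $\bar{Z}$ by joining each $B\bar{P}_j$ to $Z$ with a cylinder $BP_j\times[0,1]$, using cellular maps which induce $P_j\surj\bar{P}_j$ and $P_j\le\Gamma$.
Then $\pi_1\bar{Z}=G$.

Since $\bar{P}_j$ embeds in $G$, the universal cover $U$ of $\bar{Z}$ consists of $\tilde{Z}/K$ together with one tree for each $j$ and each coset in $G/\bar{P}_j=\Gamma/P_jK$.
Each tree is joined to $\tilde{Z}/K$ by a cylinder on a classifying space for $N_j$.
By (2), the resulting map
\[
\bigoplus_j\bigoplus_{t\in T_j}H_q(tN_jt^{-1};\Z)\rightarrow H_q(K;\Z)=H_q(\tilde{Z}/K;\Z)
\]
is an isomorphism for $q\ge1$.
The Mayer-Vietoris sequence gives $H_q(U;\Z)=0$ for $q\ge2$, so $U$ is contractible.

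The pair $(\bar{Z},Z)$ has no cells above dimension two.
Hence $H^i(G;\Z G)\cong H^i(\Gamma;\Z G)$ as right $\Z G$-modules for $i\ge3$.
The right hand side is the cohomology of $C^*_K$, where $C^*=\op{Hom}_\Gamma(C_*(\tilde{Z}),\Z\Gamma)$.
By (2), $K$ is a free product of free groups, so its augmentation ideal $J$ is a free $\Z K$-module.
Each $C^q$ is also free over $\Z K$.
We obtain a short exact sequence of complexes
\[
0\rightarrow C^*\otimes_{\Z K}J\rightarrow C^*\rightarrow C^*_K\rightarrow0
\]
in which the first term has cohomology $H^*(\Gamma;\Z\Gamma)\otimes_{\Z K}J$.
For any module $D$, the map $D\otimes_{\Z K}J\rightarrow D$ has cokernel $D_K$ and kernel $H_1(K;D)$.
So the long exact sequence breaks into the sequences (\ref{eq: two columns}).
\end{proof}

We want a filling that forces a given element $g$ into a given subgroup $S$.
To arrange this, we add a free generator $x$ and force both $x$ and $xg$ into $S$.
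The next lemma supplies the peripheral subgroups.

\begin{lemma}\label{lem: peripheral}
Let $F_1,F_1',\dots,F_m,F_m'$ be a malnormal family of quasiconvex subgroups of a torsion free hyperbolic group $A$, and let $g_j\in A\setminus F_jF_j'$.
Let $\Gamma=A*\langle x_1\rangle*\cdots*\langle x_m\rangle$, where each $x_j$ has infinite order.
Then the subgroups
\[
P_j=F_j*\langle x_j\rangle,\qquad P_j'=F_j'*\langle x_jg_j\rangle\qquad(1\le j\le m)
\]
form a malnormal family of quasiconvex subgroups of $\Gamma$.
\end{lemma}
\begin{proof}
By normal forms, $P_j$ is undistorted in $\Gamma$ and $P_j\cap A=F_j$.
The automorphism which sends $x_j$ to $x_jg_j$ and fixes the other factors gives the corresponding statements for $P_j'$.
This proves quasiconvexity.

Let $\mc{T}$ be the Bass-Serre tree with vertex set $\Gamma/A$ and an edge $(\gamma,j)$ from $\gamma A$ to $\gamma x_jA$ for each $\gamma\in\Gamma$ and each $j$.
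The edges $(\gamma,j)$ with $\gamma\in P_j$ form a subtree $\mc{T}_j$, and $P_j$ is transitive on its vertices.
Since $x_jg_jA=x_jA$, the group $P_j'$ defines a subtree $\mc{T}_j'$ in the same way.
Associate the tree $\gamma\mc{T}_j$ to the coset $\gamma P_j$ and the tree $\gamma\mc{T}_j'$ to the coset $\gamma P_j'$.
We must show that no $h\neq1$ stabilizes two distinct cosets of members of the family.
Such an $h$ would preserve both of the associated trees.

Suppose $h$ fixes a vertex.
Edge stabilizers are trivial, so this vertex is unique and lies in both trees.
After conjugating, we may assume that it is $A$.
Then both cosets have representatives in $A$, and $h$ stabilizes two distinct cosets in $A$ of members of the family $F_1,F_1',\dots,F_m,F_m'$.
This contradicts malnormality.

Otherwise the axis of $h$ lies in both trees.
After conjugating, we may assume that it contains an edge $(1,j)$.
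The only cosets whose trees contain this edge are $P_j$ and $P_j'$.
So $\mc{T}_j$ and $\mc{T}_j'$ share a second edge at the vertex $A$.
The edges of $\mc{T}_j$ at $A$ are the $(\gamma,j)$ with $\gamma\in F_j\cup F_jx_j^{-1}$, and those of $\mc{T}_j'$ are the $(\gamma,j)$ with $\gamma\in F_j'\cup F_j'g_j^{-1}x_j^{-1}$.
Since $F_j\cap F_j'=1$, the sets $F_j$ and $F_j'g_j^{-1}$ must intersect.
This gives $g_j\in F_jF_j'$, a contradiction.
\end{proof}

\begin{prop}\label{prop: absorb}
Let $A$ be a torsion free hyperbolic group, let $\pi\colon A\surj Q$ be a surjection onto a finitely presented group and let $S_1,\dots,S_r$ be noncyclic subgroups of $\ker\pi$, with $r\ge1$.
Then there is a finitely generated free group $F$ and a Dehn filling $G=\Gamma/K$ of $\Gamma=A*F$ with the following properties.
\begin{enumerate}
\item The hypotheses of Proposition \ref{prop: free filling} hold.
\item The extension of $\pi$ to $\Gamma$ which is trivial on $F$ descends to a map $\bar{\pi}\colon G\surj Q$.
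\item The kernel of $\bar{\pi}$ is finitely generated and is the image of each $S_i$.
\end{enumerate}
\end{prop}
\begin{proof}
By passing to subgroups, we may assume that each $S_i$ is finitely generated.
Fix finite generating sets for the $S_i$ and a finite symmetric generating set for $A$.
Since $Q$ is finitely presented, there is a finite set $E\subseteq\ker\pi$ which normally generates $\ker\pi$.
Enlarge $E$ so that it contains $asa^{-1}$ for every generator $a$ of $A$ and every generator $s$ of every $S_i$.

List the pairs $(g,i)$ with $g\in E\setminus S_i$ as $(g_1,i_1),\dots,(g_m,i_m)$.
By Lemma \ref{lem: family}, there is a malnormal family of quasiconvex free subgroups $F_j,F_j'\le S_{i_j}$ of rank two.
Since $g_j\notin S_{i_j}$, Lemma \ref{lem: peripheral} applies.
Let $F$ be free on $x_1,\dots,x_m$, and let $P_j,P_j'\le\Gamma$ be the resulting free groups of rank three.

By a lemma of Baumslag \cite{Bau}, if $L$ is a nonabelian free group, then every finite set of nontrivial elements of $L*\Z$ is disjoint from the kernel of some retraction $L*\Z\surj L$.
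So there are retractions $P_j\surj F_j$ and $P_j'\surj F_j'$ whose kernels define a filling long enough for Theorem \ref{thm: filling}.
This gives (1).
Each $P_j$ and $P_j'$ maps trivially to $Q$, which gives (2).

Let $\bar{S}_i\le\ker\bar{\pi}$ be the image of $S_i$.
The images of $x_j$ and $x_jg_j$ both lie in $\bar{S}_{i_j}$.
Hence $A$ surjects onto $G$, and each $\bar{S}_i$ contains the image of $E$.
By the choice of $E$, the subgroup $\bar{S}_i$ is normal in $G$ and contains a normal generating set of $\ker\bar{\pi}$.
This gives (3).
\end{proof}

\section{Branched Manifolds}\label{sec: branched}

We now generalize the example from the introduction.
A presentation of a module is turned into a space with one $n$-manifold for each generator and one branching hypersurface for each relation.

\begin{prop}\label{prop: model}
Let $Q$ be a finitely generated group, let $M$ be a finitely presented right $\Z Q$-module and let $n\ge3$.
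There is a torsion free hyperbolic group $A$ with a finite $n$-dimensional classifying space and a surjection $\pi\colon A\surj Q$ such that the following hold, where $D=H^n(A;\Z A)$.
\begin{enumerate}
\item $H^i(A;\Z A)=0$ for all $i\ge2$ with $i\neq n$.
\item $D$ has a nonempty finite generating set, each element of which is fixed by a noncyclic subgroup of $\ker\pi$.
\item $D\otimes_{\Z A}\Z Q\cong M$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a presentation of $M$ with generators $d_1,\dots,d_r$ and relations $\rho_1,\dots,\rho_s$, where $r,s\ge1$.
Write each relation as a formal sum of terms $\varepsilon d_jq$ with $\varepsilon=\pm1$ and $q\in Q$.
We make two changes which do not affect $M$.
First, add the two terms $d_j-d_j$ to every relation, for every $j$.
Second, include the negative of every relation in the list.
Now each relation has at least two terms, and each $d_j$ occurs the same number $l_j\ge1$ of times with each sign.

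Let $\Sigma$ be as in Lemma \ref{lem: chambers} and let $X_j$ be the manifold given by that lemma for $l=l_j$.
Match the terms $\varepsilon d_jq$ with the boundary components of $X_j$ so that each term is matched with a copy of $\varepsilon\Sigma$.
Take a copy $\Sigma_i$ of $\Sigma$ for each relation $\rho_i$, and identify with it every boundary component matched with a term of $\rho_i$.
Finally, add a new vertex, an edge from this vertex to a point of each $\Sigma_i$, and a loop at this vertex for each generator of $Q$.
Call the resulting compact connected polyhedron $Z$.

Locally, $Z$ is obtained by gluing hyperbolic half-spaces along their boundaries and attaching intervals at points.
So $Z$ is locally CAT$(-1)$ by \cite[Chapter II.11]{BH}.
Hence $Z$ is aspherical and $A=\pi_1Z$ is torsion free and hyperbolic.
The space $Z$ is also a graph of spaces with $\pi_1$-injective attaching maps.
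In particular, $\pi_1X_j$ and $\pi_1\Sigma_i$ embed in $A$.

We define $\pi$ by building a cover $\hat{Z}\rightarrow Z$ from the spaces $X_j\times Q$ and $\Sigma_i\times Q$.
For each term $\varepsilon d_jq$ of $\rho_i$ and each $q'\in Q$, identify the matching boundary component of $X_j\times\{qq'\}$ with $\Sigma_i\times\{q'\}$.
Add a vertex $v_{q'}$ for each $q'\in Q$.
Join it to each $\Sigma_i\times\{q'\}$, and to $v_{cq'}$ for each generator $c$ of $Q$.
Then $\hat{Z}$ is connected, and $Q$ acts freely on the right with quotient $Z$.
This gives $\pi\colon A\surj Q$.
Each $X_j$ lifts to $\hat{Z}$, so $\pi_1X_j\le\ker\pi$.

Let $Y\subseteq Z$ be the union of the $\Sigma_i$ and the added edges, and let $\tilde{Y}$ be its preimage in the universal cover $\tilde{Z}$.
Call a component of the preimage of some $\Sigma_i$ a \emph{wall}, and a component of $\tilde{Z}\setminus\tilde{Y}$ a \emph{chamber}.
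Walls are copies of $\mathbb{H}^{n-1}$ and chambers are open convex subsets of $\mathbb{H}^n$.
They have orientations which are preserved by $A$.
Let $\mc{W}$ and $\mc{C}$ be the sets of walls and chambers.
Then $H^*_c(\tilde{Z}\setminus\tilde{Y};\Z)$ is the permutation module $\Z\mc{C}$, concentrated in degree $n$.
The complement of the walls in $\tilde{Y}$ is one dimensional.
So in degrees at least two, $H^*_c(\tilde{Y};\Z)$ is $\Z\mc{W}$, concentrated in degree $n-1$.
The long exact sequence for compactly supported cohomology shows that $H^i(A;\Z A)=0$ when $i\ge2$ and $i\neq n-1,n$.
It also gives an exact sequence
\[
0\rightarrow H^{n-1}(A;\Z A)\rightarrow\Z\mc{W}\xrightarrow{\ \delta\ }\Z\mc{C}\rightarrow D\rightarrow0.
\]
Up to an overall sign, $\delta$ sends a wall over $\Sigma_i$ to the sum of the adjacent chambers, taken with the signs of the corresponding terms of $\rho_i$.

The adjacency graph of walls and chambers is a subgraph of a Bass-Serre tree, and every wall has valence at least two.
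A nonempty finite set of walls, together with all adjacent chambers, therefore spans a finite forest whose leaves are chambers.
Such a leaf is adjacent to exactly one wall of the set.
Applying this to the support of a nonzero element of $\Z\mc{W}$ shows that $\delta$ is injective, which proves (1).

The module $D$ is generated by one chamber over each $X_j$, and this chamber is fixed by a conjugate of $\pi_1X_j$.
This proves (2).

Finally, take coinvariants of $\ker\pi$.
The modules $\Z\mc{W}$ and $\Z\mc{C}$ become the free abelian groups on the pieces $\Sigma_i\times\{q\}$ and $X_j\times\{q\}$ of $\hat{Z}$.
Writing $d_jq$ for $X_j\times\{q\}$, the induced map sends $\Sigma_i\times\{q'\}$ to $\rho_iq'$.
Its cokernel is $M$, so (3) follows from right exactness.
\end{proof}

\section{The Main Theorem}\label{sec: main}

\MainThm*

\begin{proof}
For each $n\in I$, let $A_n\surj Q$ be given by Proposition \ref{prop: model} for the module $M_n$ in dimension $n$.
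Let $A$ be the free product of the $A_n$ and let $\pi\colon A\surj Q$ be the induced map.
Let $S_1,\dots,S_r\le\ker\pi$ be the noncyclic subgroups from Proposition \ref{prop: model}(2), for all $n\in I$ together.
Proposition \ref{prop: absorb} gives a group $\Gamma=A*F$, a filling $G=\Gamma/K$ and a surjection $G\surj Q$ with finitely generated kernel $N$.
By Proposition \ref{prop: free filling}, $G$ is torsion free and hyperbolic and has a finite classifying space of dimension $\max I$.

Write $D^i=H^i(\Gamma;\Z\Gamma)$.
By (\ref{eq: free product}) and Proposition \ref{prop: model}(1), we have $D^i=0$ for $i\ge2$ outside $I$, and
\[
D^n\cong H^n(A_n;\Z A_n)\otimes_{\Z A_n}\Z\Gamma\qquad\text{for }n\in I.
\]
The vanishing statement now follows from (\ref{eq: two columns}).
If $n\in I$, then $n+1\notin I$, so (\ref{eq: two columns}) gives an isomorphism of right $\Z G$-modules
\[
H^n(G;\Z G)\cong D^n_K.
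\]

We claim that $N$ acts trivially on $D^n_K$.
This module is generated by elements $d$, each fixed by the image of some $S_i$.
That image is all of $N$.
Since $N$ is normal, for $g\in G$ and $\nu\in N$ we have
\[
(dg)\nu=d(g\nu g^{-1})g=dg,
\]
which proves the claim.
Therefore
\[
D^n_K\cong D^n_K\otimes_{\Z G}\Z Q\cong H^n(A_n;\Z A_n)\otimes_{\Z A_n}\Z Q\cong M_n
\]
by Proposition \ref{prop: model}(3).
\end{proof}

Corollary \ref{cor: abelian} follows by taking $Q=1$ and $I=\{n\}$, and using (\ref{eq: top degree}) for the statement about fields.

For Theorem \ref{thm: fields} we need finitely presented modules which are divisible by prescribed primes.
A single prime $p$ is handled by the module $\Z[t^{\pm1}]/(t-p)\cong\Z[1/p]$.
For infinitely many primes, we put the infinitely many conditions into the relations of the group and then use Higman's embedding theorem.

\begin{lemma}\label{lem: divisible}
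Let $\Pi$ be a recursively enumerable set of primes.
There is a finitely presented group $Q$ and a finitely presented right $\Z Q$-module $M$ such that, for every characteristic $p$, we have $M\otimes_\Z\F_p=0$ if and only if $p\in\Pi$.
\end{lemma}
\begin{proof}
Write $t_p=b^{-p}ab^p$ and $u_p=t_p^{-1}ut_p$, and define
\[
Q_0=\left\langle a,b,u,v\mid u_p^{\,p}=u\text{ for all }p\in\Pi\right\rangle.
\]
Let $M_0$ be the right $\Z Q_0$-module with generators $e,f$ and the five relations
\[
ea=e,\qquad eb=e,\qquad eu=e+f,\qquad fu=f,\qquad ev=f.
\]

Let $p\in\Pi$.
Since $et_p=e$, we have $eu_p=e+ft_p$ and $(ft_p)u_p=ft_p$.
Thus
\[
e+f=eu=eu_p^{\,p}=e+p\,ft_p.
\]
So $f$ and $e=fv^{-1}$ lie in $pM_0$, and $M_0\otimes\F_p=0$.

For the other characteristics, let $R=\Z[1/p:p\in\Pi]$ and let $V$ be the free $R$-module with basis consisting of $y$ and elements $z_i$ for $i\in\Z$.
Define automorphisms of $V$, acting on the right, by
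\[
z_ib=z_{i+1},\qquad z_{-p}a=\tfrac1pz_{-p}\ \ (p\in\Pi),\qquad yu=y+z_0,\qquad yv=z_0,\qquad z_0v=y,
\]
where each of $a,b,u,v$ fixes the remaining basis elements.
For $p\in\Pi$, the automorphism $t_p$ is diagonal, fixes $y$ and sends $z_0$ to $z_0/p$.
So $u_p$ sends $y$ to $y+z_0/p$ and fixes every $z_i$, whence $u_p^{\,p}=u$.
Thus $V$ is a $\Z Q_0$-module, and there is a module map $M_0\rightarrow V$ with $e\mapsto y$ and $f\mapsto z_0$.
If $p\notin\Pi$ is a characteristic, then $y$ is nonzero in $V\otimes\F_p$.
Hence $M_0\otimes\F_p\neq0$.

The group $Q_0$ is finitely generated and recursively presented, so it embeds in a finitely presented group $Q$ by \cite{Hig}.
The module $M=M_0\otimes_{\Z Q_0}\Z Q$ is finitely presented, and as an abelian group it is a direct sum of copies of $M_0$.
\end{proof}

\FieldThm*

\begin{proof}
Suppose $G$ is torsion free and hyperbolic with $\op{cd}G=n$, and let $D=H^n(G;\Z G)$.
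This is a nonzero finitely presented module.
By (\ref{eq: top degree}), a characteristic $p$ lies in $\Pi(G)$ if and only if $D\otimes\F_p=0$.

If $0\in\Pi(G)$, then the finitely many generators of $D$ are torsion, so $D$ has a finite exponent $m>1$.
The primes outside $\Pi(G)$ are exactly those dividing $m$, and (1) holds.
Suppose instead that $0\notin\Pi(G)$.
Fix a finite presentation of $D$ with generators $d_j$ and relations $\rho_i$.
A prime $p$ lies in $\Pi(G)$ if and only if, in the free module on the $d_j$, each $d_j$ is a $\Z G$-linear combination of the $\rho_i$ and the elements $pd_l$.
One can enumerate these combinations and test them for equality, since $G$ has solvable word problem.
So (2) holds.

Conversely, apply Theorem \ref{thm: main} with $I=\{n\}$.
In case (1), take $Q=1$ and $M_n=\Z/m$, where $m$ is the product of the primes outside $\Pi$.
In case (2), take the group and module from Lemma \ref{lem: divisible}.
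In both cases $M_n\neq0$, so $\op{cd}G=n$, and $\Pi(G)=\Pi$ by the first paragraph.
\end{proof}

\end{document}
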